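\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\g}{\mathbf g}
\renewcommand{\O}{\mathcal O}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Optimal growth of dynamical determinants for Gevrey Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

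\begin{document}
\maketitle

\section*{Introduction}

\subsection*{Counting resonances in Gevrey regularity}

Let $M$ be a compact connected manifold of dimension $n$, and let $X$ be a vector field on $M$ that generates an Anosov flow $(\phi_t)_{t\in\R}$. To a smooth potential $V:M\to\C$ is attached the \emph{dynamical determinant}
\[
\zeta_{X,V}(z)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\#}{T_\gamma}\,\frac{e^{\int_\gamma V}e^{-zT_\gamma}}{|\det(I-\Pc_\gamma)|}\Big),\qquad \Re z\gg1 .
\]
The sum is over the closed orbits, and $T_\gamma$, $T^\#_\gamma$, $\Pc_\gamma$ are the length, the primitive length and the linearized Poincar\'e map of $\gamma$. This function extends to $\C$, and its zeros are the Ruelle--Pollicott resonances of $X+V$ \cite{GLP,DZ}. We write $N_{X,V}(r)$ for the number of zeros of modulus at most $r$, and omit $V$ when it is zero.

Upper bounds on $N_{X,V}(r)$ depend on the regularity of the data. For real-analytic flows, the work of Rugh \cite{Rugh} and Fried \cite{Fried} gives $\O(r^n)$. For flows in the Gevrey class $\G^s$, $s\geq1$, Guedes Bonthonneau and J\'ez\'equel \cite{GJ} proved that $|\zeta_{X,V}(z)|\leq C\exp(C|z|^{ns})$. J\'ez\'equel \cite{J26} recently lowered the exponent, and obtained for $s>1$
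\[
N_{X,V}(r)=\O\big(r^{1+(n-1)s}\big).
\]
He has the same bound for $\log|\zeta_{X,V}|$, with an extra logarithm when the exponent is an integer. The lower bounds known for general Anosov flows are far from this: they are sublinear, and concern strips \cite{JZ,JT}.

We show that the exponent $1+(n-1)s$ is optimal, and also that it can be lowered for most flows. The deciding factor is whether the flow \emph{preserves a volume}, that is, a measure with a continuous positive density.

A lower bound of this size cannot hold for every flow, since $N_X(r)\asymp r$ for the constant-time suspension of a cat map. We will therefore consider the \emph{time changes} $X/\tau$, where $\tau$ is a positive function. We take $\tau$ in the Banach algebra $\E=\E^{s,H}$ of $\G^s$ functions defined in \S\ref{sec:gevrey}. The parameter $H$ is any large enough number, and these algebras exhaust $\G^s(M)$. Following \cite{HSY}, a property holds for \emph{almost every} $\tau$ if there is a compactly supported random real element $\omega$ of $\E$ such that, for every real $\tau_0\in\E$, almost surely $\tau_0+\omega$ has the property or fails to be positive. Such a property holds on a dense set of positive functions.

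\begin{theorem}\label{thm:main}
Let $s>1$ and let $X$ be a $\G^s$ Anosov vector field on a $\G^s$ manifold $M$ of dimension $n$.
\begin{enumerate}[label=(\roman*)]
\item If $X$ preserves no volume, there is $\epsilon>0$ such that, for all $\tau,V\in\G^s(M)$ with $\tau>0$,
\[
|\zeta_{X/\tau,V}(z)|\leq C\exp\big(C|z|^{1+(n-1)s-\epsilon}\big),\qquad N_{X/\tau,V}(r)=\O\big(r^{1+(n-1)s-\epsilon}\big).
\]
\item If $X$ preserves a volume, then for almost every $\tau$ there is $C>0$ such that, for all $r\geq C$,
\[
C^{-1}r^{1+(n-1)s}\leq N_{X/\tau}(r)\leq C\,r^{1+(n-1)s}.
\]
\end{enumerate}
\end{theorem}

Case (i) occurs as soon as $|\det\Pc_\gamma|\neq1$ for one closed orbit, which is an open and dense condition on $X$. In dimension three we find the exact exponent for every flow, and we do the same for analytic flows in all dimensions. When $n=3$, let
\[
\delta=\sup_\mu\Big(\frac{h_\mu}{\lambda_u(\mu)}+\frac{h_\mu}{\lambda_s(\mu)}\Big),
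\]
where $\mu$ runs over the ergodic invariant probability measures, $h_\mu$ is the entropy, and $\lambda_u(\mu)>0>-\lambda_s(\mu)$ are the non-zero Lyapunov exponents. The quantity in brackets is Young's expression \cite{Young} for the dimension of $\mu$ transversally to the flow.

\begin{theorem}\label{thm:exact}
Let $X$ be a $\G^s$ Anosov vector field. Set $\rho=3+(s-1)\delta$ if $n=3$ and $s\geq1$, and $\rho=n$ if $s=1$ and $n$ is arbitrary. In both cases $\zeta_{X/\tau,V}$ has order at most $\rho$ for all $\tau,V\in\G^s(M)$ with $\tau>0$. For almost every $\tau$, and for a residual set of $\tau$, the order of $\zeta_{X/\tau}$ is exactly $\rho$ and
\[
\limsup_{r\to+\infty}\frac{\log N_{X/\tau}(r)}{\log r}=\rho .
\]
\end{theorem}

\subsection*{Spreading invariant measures}

Both results come from bounds valid for all Gevrey Anosov flows. From now on $d=n-1$ and $p=1/(ds)$, and $M$ carries a Riemannian metric. For small $\ell>0$, let
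\[
\Pi^-(\ell)=\sup_\mu\frac{\ell}{\sup_x\mu(B(x,\ell))},\qquad
\Pi^+(\ell)=\sup_\mu\frac{\ell}{\big(\int\mu(B(x,\ell))^p\,\mathrm d\mu(x)\big)^{1/p}},
\]
where $\mu$ runs over the invariant probability measures. These numbers count the tubes of length $1$ and radius $\ell$ among which an invariant measure can be spread, either uniformly or on average. They satisfy $c\leq\Pi^-\leq\Pi^+\leq C\ell^{-d}$. We set
\[
\delta^\pm=\limsup_{\ell\to0}\frac{\log\Pi^\pm(\ell)}{\log(1/\ell)}\in[0,d].
\]

\begin{theorem}\label{thm:upper}
Let $s>1$ and let $\tau,V\in\G^s(M)$ with $\tau>0$. Then, for large $r$,
\[
\max_{|z|\leq r}\log|\zeta_{X/\tau,V}(z)|\leq Cr^n\,\Pi^+(r^{1-s}),\qquad N_{X/\tau,V}(r)\leq Cr^n\,\Pi^+(r^{1-s}).
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $s\geq1$. There is a number $\rho$, with
\[
n+(s-1)\delta^-\leq\rho\leq n+(s-1)\delta^+,
\]
such that for almost every $\tau$, and for a residual set of $\tau$, both the order of $\zeta_{X/\tau}$ and $\limsup\log N_{X/\tau}(r)/\log r$ are equal to $\rho$.
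\end{theorem}

Since $n+(s-1)d=1+(n-1)s$, Theorem \ref{thm:upper} contains the Anosov case of the scalar bounds of \cite{J26}, and removes the logarithm from them.

\begin{remark}
Two questions are left open. We prove that $\delta^-=\delta^+$ when $n=3$ and when a volume is preserved, but we do not know it for the remaining flows in dimension $n\geq4$. Also, for $s=1$ we determine the order, but we do not obtain a two-sided bound as precise as Theorem \ref{thm:main}(ii).
\end{remark}

\subsection*{Ideas of the proofs and related work}

Here is a heuristic reading of the formula $r^n\Pi(r^{1-s})$. Up to errors of size $e^{-r}$, a $\G^s$ function behaves like an analytic one on balls of radius $r^{1-s}$. A tube of that radius should then account for $r^n$ resonances in the disc of radius $r$, as an isolated closed orbit does. But a determinant is a sum over permutations, and a permutation of tubes that follows the flow defines an invariant measure. Tubes only count insofar as such a measure can occupy them, and for a dissipative flow it cannot occupy them all.

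Several of our tools have a history. The passage from the flow to maps between transverse discs is that of \cite{Rugh,Fried,J26}, although we use no Markov partition. Weighted Fourier bases were used in \cite{FR,J24}, and the scale $r^{1-s}$ is the width of the complex neighbourhoods of \cite{GJ}. Refining a cover according to the spectral parameter, in order to get a fractal exponent, is an idea of Guillop\'e, Lin and Zworski \cite{GLZ}. The approximation of a measure-preserving map by a permutation of cubes is due to Lax \cite{Lax}. The principle that maximal growth is typical in a holomorphic family comes from Christiansen \cite{Chr}, and was applied to expanding circle maps by Bandtlow and Naud \cite{BN}. The closest lower bound is J\'ez\'equel's \cite{J24}: the optimal exponent is attained by a dense set of analytic Anosov diffeomorphisms of the two-torus. The last two papers start from examples with explicit spectrum. We need no such example, because we extract from the determinant the factor that belongs to a chosen family of closed orbits.

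\subsection*{Structure of the paper}

In \S\ref{sec:prelim} we build long and well separated families of closed orbits. Theorem \ref{thm:upper} is proved in \S\ref{sec:upper}. In \S\ref{sec:lower} we prove Theorem \ref{thm:lower} and Theorem \ref{thm:main}(ii). In \S\ref{sec:exponents} we estimate $\delta^\pm$, which gives Theorem \ref{thm:main}(i) and Theorem \ref{thm:exact}. The positive constants $c$ and $C$ may change from line to line, and never depend on $r$ or $\ell$.

\section{Gevrey cutoffs and closed orbits}\label{sec:prelim}

After fixing notation in \S\ref{sec:gevrey} and \S\ref{sec:chains}, we show in \S\ref{sec:packing} that $\Pi^-(\ell)$ is achieved, up to a constant, by closed orbits that stay at distance $c\ell$ from themselves and from each other.

\subsection{Gevrey functions}\label{sec:gevrey}

Fix a finite $\G^s$ atlas, each chart of which extends to a neighbourhood of the closure of its domain. The space $\E=\E^{s,H}$ consists of the functions $f:M\to\C$ for which
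\[
\|f\|=\max_{\text{charts}}\ \sum_{\alpha\in\N^n}\frac{\sup|\partial^\alpha f|}{H^{|\alpha|}\alpha!^s}<+\infty .
\]
By the Leibniz formula, it is a Banach algebra. We freely use that $\G^s$ is stable under composition, implicit functions and flows of vector fields, with uniform constants (see \cite[\S1.1]{GJ}). The next lemma is a classical construction \cite[Theorem 1.3.5]{Hor}.

\begin{lemma}\label{lem:cutoff}
Let $s>1$. For every $r\geq1$ there is a probability density $\vartheta_r$ on $\R^d$, supported in the ball of radius $r^{1-s}$, such that $\|\partial^\alpha\vartheta_r\|_{L^1}\leq e^{Cr}C^{|\alpha|}\alpha!^s$.
\end{lemma}

\begin{proof}
In one variable, convolve the uniform densities on the intervals $[0,a_j]$, where $a_j=c\max(j,r)^{-s}$ for $j\geq1$. The support has length $\sum a_j\leq Ccr^{1-s}$. The $k$-th derivative has $L^1$ norm at most $2^k/(a_1\cdots a_k)\leq(2/c)^ke^{sr}k!^s$. Choose $c$ small and take a tensor product.
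\end{proof}

The following bound on $\Pi^+$ will be used several times.

\begin{lemma}\label{lem:cover}
If a set covered by $Q$ balls of radius $\ell/2$ has measure at least $m$ for every invariant probability measure, then $\Pi^+(\ell)\leq\ell\,Q\,m^{-1-ds}$. In particular $\Pi^+(\ell)\leq C\ell^{-d}$, and $\Pi^\pm(\ell)\asymp\ell^{-d}$ if $X$ preserves a volume.
\end{lemma}

\begin{proof}
Split the union of the balls into $Q$ disjoint Borel sets $A_i$, each contained in one ball. By H\"older's inequality, $\int\mu(B(x,\ell))^p\mathrm d\mu\geq\sum\mu(A_i)^{1+p}\geq m^{1+p}Q^{-p}$. For the last claims, apply this to $M$, and test $\Pi^-$ on the invariant volume.
\end{proof}

We also have $\Pi^-\geq c$, since invariance implies $\mu(B(x,\ell))\leq C\ell$.

\subsection{Steps and chains}\label{sec:chains}

Choose a finite union $\Sigma$ of $\G^s$ discs of dimension $d$, transverse to $X$ and with disjoint closures, a compact set $K\subset\Sigma$, and times $0<t_0<T_0$, with the following properties. Successive crossings of an orbit with $\Sigma$ are at least $t_0$ apart, and every open orbit segment of length $T_0$ meets $K$. This is standard, see \cite{BW}. Each disc is given fixed Euclidean coordinates, in which cubes and distances on $\Sigma$ are understood. We also fix compact sets $K\subset K_1\subset K_2\subset K_3\subset\Sigma$, each in the interior of the next. When $s>1$, we fix a $\G^s$ function $\chi:\Sigma\to[0,1]$, supported in $K_1$ and equal to $1$ on $K$.

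A \emph{step} is a pair $(x,t)$ with $x,\phi_t(x)\in K_3$ and $0<t\leq T_0+1$. It extends to a Poincar\'e map $F(y)=\phi_{t(y)}(y)$ on a ball of fixed radius around $x$. These maps are uniformly $\G^s$ and uniformly bi-Lipschitz.

Fix continuous Euclidean norms on the stable and unstable bundles $E_s$, $E_u$ that are adapted to the flow. At $x\in K_3$, \emph{adapted coordinates} are affine coordinates on $\Sigma$, centred at $x$, which identify the projections along $X$ of $E_s(x)$ and $E_u(x)$ isometrically with the two factors of $\R^d=\R^{d_s}\times\R^{d_u}$. Let $F$ be the Poincar\'e map of a step $(x,t)$, read in coordinates adapted at points $\epsilon$-close to $x$ and $\phi_t(x)$. On a ball of radius $\O(\epsilon)$ around the origin we then have, uniformly as $\epsilon\to0$,
\begin{equation}\label{eq:hyp}
\mathrm dF=A+o(1),\qquad A=\operatorname{diag}(A_s,A_u),\qquad\|A_s\|,\ \|A_u^{-1}\|\leq\lambda_0<1,
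\end{equation}
with $A$ constant and uniformly bounded.

A \emph{chain} consists of a finite set $I$, a permutation $\sigma$ of $I$, and steps $(x_i,t_i)_{i\in I}$, with Poincar\'e maps $F_i$. Its \emph{jumps} are the numbers $\epsilon_i=\dist(\phi_{t_i}(x_i),x_{\sigma i})$. It is \emph{exact} if they all vanish, in which case it describes a finite family of closed orbits, possibly with repetitions. We need the shadowing lemma in a localized form.

\begin{lemma}\label{lem:shadow}
There are $\lambda\in(0,1)$, $C_1\geq1$ and $\epsilon_*>0$ with the following property. For every chain with small enough jumps, there is a unique family $(y_i)_{i\in I}$ in $\Sigma$ with $F_i(y_i)=y_{\sigma i}$ and $\dist(x_i,y_i)\leq\epsilon_*$. It satisfies
\[
\dist(x_i,y_i)\leq C_1\max_{k\in\Z}\lambda^{|k|}\epsilon_{\sigma^ki}.
\]
\end{lemma}

\begin{proof}
In coordinates adapted at the $x_i$, write $F_i(y)=b_i+A_iy+R_i(y)$. Here $|b_i|\leq C\epsilon_i$, $R_i(0)=0$, and $R_i$ has a small Lipschitz constant near $0$. Take $\lambda\in(\lambda_0,1)$ and $w_i=\max_k\lambda^{|k|}\epsilon_{\sigma^ki}$, so that $\lambda w_i\leq w_{\sigma i}\leq\lambda^{-1}w_i$. The operator $(y_i)\mapsto(y_{\sigma i}-A_iy_i)$ is inverted by two geometric series. Its inverse is uniformly bounded, both for the sup norm and for the norm $\max|y_i|/w_i$. The contraction principle gives the result.
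\end{proof}

\subsection{Separated families of closed orbits}\label{sec:packing}

Let $\Gamma$ be a finite set of distinct primitive closed orbits, identified with their union, and let $T_\Gamma$ be its total length. We say that $\Gamma$ is \emph{$\ell$-separated} if distinct points of $\Gamma\cap K_1$ are at distance at least $\ell$.

\begin{prop}\label{prop:packing}
There is $c>0$ such that, for every small $\ell$, there is a $c\ell$-separated family $\Gamma$ with $T_\Gamma\geq c\,\Pi^-(\ell)$.
\end{prop}

The proof uses the following form of Birkhoff's theorem.

\begin{lemma}\label{lem:birkhoff}
Let $(a_{vw})$ be a non-negative square matrix in which, for each $v$, row $v$ and column $v$ have the same sum, and this sum is at most $1$. There are a set $I$ of indices with $|I|\geq\sum a_{vw}$ and a permutation $\sigma$ of $I$ such that $a_{v,\sigma v}>0$ for all $v\in I$.
\end{lemma}

\begin{proof}
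Add a diagonal matrix to make the matrix doubly stochastic, and write the result as an average of permutation matrices. For a permutation $\sigma$ that occurs, let $I_\sigma=\{v:a_{v,\sigma v}>0\}$. The indices outside $I_\sigma$ are fixed by $\sigma$, so $\sigma$ permutes $I_\sigma$. The average of $|I_\sigma|$ is at least $\sum a_{vw}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packing}]
\textbf{Bounded multiplicity.} Write $\Pi=\Pi^-(\ell)$ and choose an invariant $\mu$ with $\sup_x\mu(B(x,\ell))\leq2\ell/\Pi$. In flow boxes $\mu=\bar\mu\otimes\mathrm dt$, where $\bar\mu$ is a measure on $\Sigma$. Its restriction to $K_2$ has mass at least $1/T_0$ and is invariant under the first return map $F$ to $K_2$. Partition $K_2$ into pieces $Q_v$ by a grid of mesh $\ell$, so that $\bar\mu(Q_v)\leq C/\Pi$.

Apply Lemma \ref{lem:birkhoff} to $a_{vw}=C^{-1}\Pi\,\bar\mu(Q_v\cap F^{-1}Q_w)$, and pick a point in $Q_v\cap F^{-1}Q_{\sigma v}$ for each $v\in I$. With their first return times, these points form a chain with jumps $\O(\ell)$. Lemma \ref{lem:shadow} turns it into an exact chain $(x_i,t_i)_{i\in I}$. We have $|I|\geq c\Pi$, and any ball of radius $4\ell$ contains $x_i$ for at most $m$ indices $i$, where $m$ does not depend on $\ell$.

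We will discard indices and move the remaining points by $\O(\ell)$. Thus every step will stay $\O(\ell)$-close to a first return to $K_2$, and so will not meet $K_1$ between its endpoints.

\textbf{Colouring.} Let $\beta=4C_1$ and choose $k_0$ with $\lambda^{k_0}\leq\beta^{-m^2}$. Cover $K_3$ by balls $B_v$ of radius $\ell$ with $\ell$-separated centres. Call $v\neq w$ neighbours if one of the dilated balls $4B_v$, $4B_w$ is joined to the other by at most $k_0$ consecutive steps (possibly none), with jumps at most $\ell$. The number of neighbours of $v$ is bounded independently of $\ell$. We may thus colour the balls with colours $1,\dots,J$, where $J$ does not depend on $\ell$, so that neighbours have different colours. Let $\ell_1=\ell$ and $\ell_{j+1}=\beta^{-m^2}\ell_j$.

We perform $J$ rounds. In round $j$ the points will move by at most $\ell_j/4$. So the total displacement from round $j$ on is at most $\ell_j/3$.

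\textbf{Round $j$.} For $v$ of colour $j$, let $I_v=\{i:x_i\in3B_v\}$. These sets are disjoint, and $|I_v|\leq m$. There are fewer than $m^2$ mutual distances between the points $x_i$, $i\in I_v$. Hence we can choose $h_v\in\{\beta^{-1}\ell_j,\dots,\beta^{-m^2}\ell_j\}$ so that none of them lies in $(h_v,\beta h_v]$. Then $\dist(x_i,x_{i'})\leq h_v$ is an equivalence relation on $I_v$. Let each remaining index be a class by itself.

Apply Lemma \ref{lem:birkhoff} to the matrix indexed by the classes,
\[
a_{\mathsf c\mathsf c'}=m^{-1}\#\{i\in\mathsf c:\sigma i\in\mathsf c'\}.
\]
In each selected class, choose an index that witnesses the positivity of the selected entry. We get a set $I'\subset I$ with $|I'|\geq|I|/m$, having at most one element in each class, and a permutation $\sigma'$ of $I'$ such that $\sigma'i$ is in the class of $\sigma i$. The jump of this new chain at $i$ is at most $h_w$ if $\sigma'i\in I_w$, and is zero if $\sigma'i$ belongs to no $I_w$.

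Replace this chain by the exact chain of Lemma \ref{lem:shadow}. Every point moves by at most $C_1\ell_j/\beta=\ell_j/4$. If $i\in I_v\cap I'$ and $|k|<k_0$, the colouring shows that $(\sigma')^{k+1}i$ lies in no $I_w$ with $w\neq v$. So $x_i$ moves by at most $C_1\max(h_v,\lambda^{k_0}\ell_j)=C_1h_v$. Two distinct indices of $I_v\cap I'$ were more than $\beta h_v$ apart. They are now at least $\beta h_v/2\geq2\ell_{j+1}$ apart, and they stay at least $\ell_{j+1}$ apart during the later rounds.

\textbf{Conclusion.} At the end we have an exact chain with at least $cm^{-J}\Pi$ indices. Suppose that two of its indices give points at distance less than $\ell_{J+1}$. Both points lie in some $2B_v$, so both indices belonged to $I_v$ in the round of $v$, which is a contradiction. Every crossing with $K_1$ of the orbits of the chain is one of the $x_i$, and the $x_i$ are distinct. So these orbits are primitive, distinct and $\ell_{J+1}$-separated. Their total length is at least $t_0cm^{-J}\Pi$.
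\end{proof}

\section{The upper bound}\label{sec:upper}

It is convenient to treat $z$, the potential and the time change together. The number of closed orbits grows at most exponentially with the length, so we can fix $C_0$ such that
\begin{equation}\label{eq:C0}
\sum_\gamma a_\gamma e^{-C_0T_\gamma}\leq1,\qquad\text{where}\quad a_\gamma=\frac{T^\#_\gamma}{T_\gamma\,|\det(I-\Pc_\gamma)|}.
\end{equation}
For $\Re V\leq-C_0$, set
\[
D(V)=\exp\Big(-\sum_\gamma a_\gamma e^{\int_\gamma V}\Big).
\]
A time change does not affect the numbers $a_\gamma$. Hence
\begin{equation}\label{eq:timechange}
\zeta_{X/\tau,V}(z)=D(\tau V-z\tau).
\end{equation}
Theorem \ref{thm:upper} follows from \eqref{eq:timechange}, Jensen's formula and the next result.

\begin{prop}\label{prop:upper}
Let $s>1$ and $H>0$. The function $D$ extends to an entire function on $\E$. For every $C'>0$ there is $C$ such that, for large $r$,
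\[
\|V\|\leq C'r\quad\Longrightarrow\quad\log|D(V)|\leq Cr^n\,\Pi^+(r^{1-s}).
\]
\end{prop}

In this section $\ell=r^{1-s}$ and $\|V\|\leq C'r$. We write $D(V)$ as the determinant of an infinite matrix depending on $r$, and then expand this determinant.

\subsection{A matrix at scale $\ell$}

For a step $(x,t)$, let
\[
\varpi(x,t)=\chi(\phi_tx)\prod_{0<u<t,\ \phi_ux\in\Sigma}\big(1-\chi(\phi_ux)\big).
\]
This weight vanishes if $t>T_0$. Take a grid of cubes $Q_v$ of side $\ell$ on $\Sigma$, with centres $x_v$, and let $\chi_v=\mathbf 1_{Q_v}*\vartheta_r$. The \emph{vertices} are the $v$ for which $\supp\chi_v$ meets $K_1$. There are $\O(\ell^{-d})$ of them, and $\sum_v\chi_v=1$ on $K_1$.

An \emph{edge} $e:v\to w$ is a Poincar\'e map $F_e$ near $x_v$, with flight time $t_e$, which extends a step of duration at most $T_0$ from $\supp\chi_v$ to $\supp\chi_w$. Boundedly many edges leave each vertex. The function
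\[
g_e(x)=\chi_w(F_ex)\,\varpi(x,t_e(x))\exp\int_0^{t_e(x)}V(\phi_ux)\,\mathrm du
\]
is supported within distance $C\ell$ of $x_v$. Lemma \ref{lem:cutoff}, together with the inequality $\|e^f\|\leq e^{\|f\|}$ in Gevrey algebras, gives
\begin{equation}\label{eq:ge}
|\partial^\alpha g_e|\leq e^{Cr}C^{|\alpha|}\alpha!^s .
\end{equation}

Near each $x_v$ we use adapted coordinates. Let $\Q=[-C_2\ell,C_2\ell]^d$, with $C_2$ so large that $\chi_v$ and all the $g_e$ starting at $v$ are supported in $\frac14\Q$. Let $Z=\frac{\pi}{C_2\ell}\Z^d$. In the Fourier basis of $\Q$, the operator $u\mapsto g_e\cdot u\circ F_e$ has matrix
\[
L_e(\xi,\xi')=\frac1{|\Q|}\int g_e(x)\,e^{i(\xi'\cdot F_e(x)-\xi\cdot x)}\,\mathrm dx,\qquad\xi,\xi'\in Z .
\]
We introduce the escape function $G(\xi)=|\xi_s|^{1/s}-|\xi_u|^{1/s}$, where $\xi=(\xi_s,\xi_u)\in\R^{d_s}\times\R^{d_u}$. For small $\theta>0$ and indices $i=(v,\xi)$, $j=(w,\xi')$, we set
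\[
\mathbf L(i,j)=\sum_{e:v\to w}e^{\theta G(\xi)}L_e(\xi,\xi')e^{-\theta G(\xi')}.
\]

\begin{lemma}\label{lem:entries}
There are $\theta,c,C>0$ such that, with $b_{(v,\xi)}=\exp(-c|\xi|^{1/s})$, we have $|\mathbf L(i,j)|\leq e^{Cr}b_i^2b_j$. The same bound holds for the term of each edge.
\end{lemma}

\begin{proof}
Fix an edge, let $A$ be the matrix from \eqref{eq:hyp}, and let $\Lambda=|\xi|+|\xi'|$. We have
\[
G({}^tA\xi')-G(\xi')\leq-c|\xi'|^{1/s},\qquad|G(\xi)-G(\tilde\xi)|\leq2|\xi-\tilde\xi|^{1/s}.
\]
So there is a small $\epsilon>0$ such that $G(\xi)-G(\xi')\leq-c\Lambda^{1/s}$ whenever $|\xi-{}^tA\xi'|\leq\epsilon\Lambda$. In that case the bound $|L_e|\leq e^{Cr}$ is enough.

Otherwise, let $\Phi=(\xi'\cdot F_e(x)-\xi\cdot x)/\Lambda$. By \eqref{eq:hyp}, there is a constant unit vector field $\partial$ with $|\partial\Phi|\geq\epsilon/2$ on $\supp g_e$. There, $a=1/\partial\Phi$ satisfies $|\partial^ka|\leq C^{k+1}k!^s$. Integrating by parts $k$ times gives $|L_e|\leq\Lambda^{-k}\sup|(\partial\circ a)^kg_e|$.

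The function $(\partial\circ a)^kg_e$ is a sum of products $\partial^{k_0}g_e\,\partial^{k_1}a\cdots\partial^{k_k}a$ with $\sum k_i=k$. The sum of $\prod k_i!$ over these products is $2^kk!$, as one sees by replacing both $a$ and $g_e$ by $(1-x)^{-1}$. Since $\prod k_i!\leq k!$, the bound \eqref{eq:ge} yields $|L_e|\leq e^{Cr}(C/\Lambda)^kk!^s$. Optimizing in $k$, we get $|L_e|\leq\exp(Cr-c\Lambda^{1/s})$. This absorbs the weights if $\theta$ is small.
\end{proof}

The entries of $\mathbf L$ are summable, so $\mathbf L$ is a trace class operator on square-summable sequences.

\begin{lemma}\label{lem:det}
If $\Re V\leq-C_0$, then $\det(I-\mathbf L)=D(V)$.
\end{lemma}

\begin{proof}
The trace of $\mathbf L^m$ is a sum over the closed paths $e_1,\dots,e_m$. By Lemma \ref{lem:entries}, all the sums over frequencies converge absolutely. For one path, the product of the $L_{e_i}$ is the matrix of $u\mapsto g\cdot u\circ F$, where $F=F_{e_m}\circ\dots\circ F_{e_1}$ and $g$ is the product of the $g_{e_i}$ along the trajectory.

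By \eqref{eq:hyp}, each $\mathrm dF_e$ strictly increases the quadratic form $|y_u|^2-|y_s|^2$. Hence $F-\mathrm{id}$ is a local diffeomorphism near $\supp g$, and it maps $\supp g$ into $\frac12\Q$. Expanding the image of $g\,\mathrm dx$ under this map in Fourier series at $0$, we find that the path contributes
\[
\sum_{\xi\in Z}\frac1{|\Q|}\int g(x)e^{i\xi\cdot(F(x)-x)}\,\mathrm dx=\sum_{F(x)=x}\frac{g(x)}{|\det(I-\mathrm dF(x))|}.
\]
Now sum over the paths and use $\sum\chi_v=1$. This shows that $\Tr\mathbf L^m$ is the sum, over the sequences of steps $(x_i,t_i)_{i\in\Z/m\Z}$ with $\phi_{t_i}(x_i)=x_{i+1}$, of
\[
\frac{e^{\int_\gamma V}}{|\det(I-\Pc_\gamma)|}\prod_i\varpi(x_i,t_i),
\]
where $\gamma$ is the closed orbit described by the sequence.

Fix $\gamma$, and let $Y\subset\R/T_\gamma\Z$ be its set of crossing times with $K_1$. A sequence describing $\gamma$ is given by a subset $S\subset Y$ of cardinality $m$ and a base point in $S$, modulo the free action of a cyclic group of order $T_\gamma/T_\gamma^\#$. Its weight is $\prod_S\chi\prod_{Y\setminus S}(1-\chi)$. These weights add up to $1$ when $S$ runs over all subsets of $Y$, and the empty set has weight zero because $\gamma$ meets $K$. Therefore
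\[
\sum_{m\geq1}\frac1m\Tr\mathbf L^m=\sum_\gamma a_\gamma e^{\int_\gamma V},
\]
with absolute convergence. The identity $\det(I-u\mathbf L)=\exp(-\sum u^m\Tr\mathbf L^m/m)$, valid for small $u$, thus extends to $u=1$.
\end{proof}

\subsection{Permutations and invariant measures}

We use the expansion (see \cite{GGK})
\begin{equation}\label{eq:koch}
\det(I-\mathbf L)=\sum_{N\geq0}(-1)^Nc_N,\qquad c_N=\sum_{|S|=N}\ \sum_{\sigma\in\mathfrak S(S)}\operatorname{sgn}(\sigma)\prod_{i\in S}\mathbf L(i,\sigma i),
\end{equation}
where $S$ runs over finite sets of indices. The key point is that the indices of a non-zero term cannot be spread over too many vertices.

\begin{lemma}\label{lem:pauli}
Suppose that $\prod_{i\in S}\mathbf L(i,\sigma i)\neq0$, and let $m_v$ be the number of indices of $S$ above the vertex $v$. Then
\[
\sum_vm_v^{1+p}\geq c\,N^{1+p}\,\Pi^+(\ell)^{-p}.
\]
\end{lemma}

\begin{proof}
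For each $i\in S$, choose an edge from the vertex of $i$ to that of $\sigma i$. This gives a chain indexed by $S$, based at the centres $x_v$, with jumps $\O(\ell)$. Lemma \ref{lem:shadow} provides $N$ orbit segments that join up into closed orbits. The segment of an index above $v$ starts within $C\ell$ of $x_v$. Let $\nu$ be the sum of the measures $\mathrm dt$ on these segments. It is invariant and has mass at least $t_0N$, so that
\[
\int\nu(B(x,\ell))^p\,\mathrm d\nu(x)\geq(t_0N)^{1+p}\big(\ell/\Pi^+(\ell)\big)^p .
\]
Write $v\approx w$ if a segment above $v$ comes within $\ell$ of a segment above $w$. Then $x_w$ is within $C\ell$ of one of the boundedly many crossings with $\Sigma$ of $\phi_{[-T_0-2,T_0+2]}(x_v)$. So each $v$ is related to boundedly many $w$. A segment spends time $\O(\ell)$ in a ball of radius $\ell$. Hence the integral above is at most
\[
C\ell^p\sum_vm_v\Big(\sum_{w\approx v}m_w\Big)^p\leq C\ell^p\sum_vm_v^{1+p}.\qedhere
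\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Write $\Pi=\Pi^+(\ell)$. Any $m$ distinct points of $Z$ satisfy $\sum|\xi|^{1/s}\geq c\ell^{-1/s}(m^{1+p}-m)$. Moreover $\ell^{-1/s}=r^{1-dp}\leq r$. By Lemma \ref{lem:pauli}, every non-zero term of $c_N$ therefore has
\[
\prod_{i\in S}b_i\leq\exp\Big(CrN-crN\Big(\frac N{r^d\Pi}\Big)^p\Big).
\]
We use this for one of the factors $b_i$ in Lemma \ref{lem:entries}. The others give
\[
\sum_{S,\sigma}\prod_{i\in S}b_ib_{\sigma i}\leq\Big(\sum_ib_i\Big)^{2N}\leq(C\ell^{-d})^{2N}\leq e^{CrN}.
\]
Consequently
\[
|c_N|\leq\exp\Big(rN\Big(C-c\Big(\frac N{r^d\Pi}\Big)^p\Big)\Big).
\]
This is at most $e^{-N}$ when $N\geq C''r^d\Pi$, for a large constant $C''$, and at most $\exp(Cr^n\Pi)$ for the other $N$. So \eqref{eq:koch} converges uniformly for $\|V\|\leq C'r$, and defines a holomorphic function of $V$ with the announced bound. By Lemma \ref{lem:det}, these functions agree with $D$ on a non-empty open set. They fit together into an entire function as $r\to+\infty$.
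\end{proof}

Since $\E^{1,H}\subset\E^{s',H}$ for all $s'>1$, the function $D$ is also entire on $\E$ when $s=1$. In all cases we set
\[
\Lc(R)=\sup_{\|V\|\leq R}\log|D(V)|,\qquad\rho=\limsup_{R\to+\infty}\frac{\log\Lc(R)}{\log R}.
\]
We have proved that
\begin{equation}\label{eq:rho_upper}
\rho\leq n+(s-1)\delta^+ .
\end{equation}
For $s=1$, this follows by letting $s'\to1$ in the bound $\rho\leq1+ds'$.

\section{Lower bounds}\label{sec:lower}

We first show, for $s>1$, that the determinant of a separated family of orbits is controlled by the values of $D$ at exponentially small perturbations of $-z\tau$. The analytic case is treated in \S\ref{sec:analytic}. We pass to typical time changes in \S\ref{sec:typical} and \S\ref{sec:volume}.

\subsection{Isolating a family of orbits}\label{sec:isolate}

In this subsection $s>1$. Choose a real $\G^s$ function $\chi_0$, compactly supported in $(0,t_0)$, with integral $1$. For $f$ on $\Sigma$ supported in $K_1$, set $\I f(\phi_ux)=\chi_0(u)f(x)$ for $x\in\Sigma$ and $0<u<t_0$, and $\I f=0$ elsewhere. Then
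\[
\int_\gamma\I f=\sum_{x\in\gamma\cap\Sigma}f(x),
\]
where the crossings, of which there are at most $T_\gamma/t_0$, are counted with multiplicity. Let $\|\cdot\|_\Sigma$ be the algebra norm of \S\ref{sec:gevrey} on $\Sigma$, with a fixed parameter that is large compared to the constants of $\chi$ and of Lemma \ref{lem:cutoff}. If $H$ is large, $\I$ is bounded from this norm to $\E$.

\begin{lemma}\label{lem:eta}
Fix $c>0$. There is $C_3$ such that, for large $r$ and every $cr^{1-s}$-separated family $\Gamma$, there is $\eta:\Sigma\to[-1,0]$, supported in $K_1$, with $\|\eta\|_\Sigma\leq e^{C_3r}$ and
\[
\prod_{x\in\gamma\cap\Sigma}(1+\eta(x))=\begin{cases}1&\text{if $\gamma$ is an iterate of an orbit of $\Gamma$,}\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\ell=r^{1-s}$ and let $\epsilon>0$ be small. Let $U$ be the $\epsilon\ell$-neighbourhood of $\Gamma\cap K_1$, and define $r'$ by $(r')^{1-s}=\epsilon\ell$. Take $\eta=-\chi\cdot(1-\mathbf 1_U*\vartheta_{r'})$. The norm bound comes from Lemma \ref{lem:cutoff}, and $\eta$ vanishes on $\Gamma$.

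Suppose that the product is not zero for $\gamma$. Then each of the successive crossings $y_i$ of $\gamma$ with $K$ is within $2\epsilon\ell$ of a point $x_i\in\Gamma\cap K_1$. The Poincar\'e map taking $y_i$ to $y_{i+1}$ sends $x_i$ to a point of $\Gamma\cap K_1$ within $C\epsilon\ell$ of $x_{i+1}$. By separation, this point is $x_{i+1}$. The uniqueness in Lemma \ref{lem:shadow} gives $x_i=y_i$.
\end{proof}

For a real function $\tau\geq1$, let $D_\Gamma(z)$ be defined like $D(-z\tau)$, with the sum restricted to the iterates of the orbits of $\Gamma$.

\begin{lemma}\label{lem:local}
The function $D_\Gamma$ is entire. For large $R$, uniformly in $\Gamma\neq\emptyset$ and $\tau\geq1$,
\[
\max_{|z|\leq R/2}\log|D_\Gamma(z)|\geq cR^nT_\Gamma .
\]
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$ and $T=\int_\gamma\tau\geq T_\gamma$. Let $\nu_1,\dots,\nu_d$ be the contracting eigenvalues of $\Pc_\gamma$ together with the inverses of the expanding ones, and let $J=|\det\Pc_\gamma|_{E_u}|$. Then $|\det(I-\Pc_\gamma^k)|^{-1}=J^{-k}\sum_{\alpha\in\N^d}\nu^{k\alpha}$. So the factor of $D_\Gamma$ due to $\gamma$ is the entire function
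\[
\prod_{\alpha\in\N^d}\big(1-e^{-zT}J^{-1}\nu^\alpha\big).
\]
We have $e^{-C(1+|\alpha|)T}\leq|J^{-1}\nu^\alpha|\leq1$. Each $\alpha$ with $|\alpha|\leq cR$ thus gives a vertical progression of zeros, with spacing $2\pi/T$ and real part in $[-R/16,0]$. Hence $D_\Gamma$ has at least $cR^{d+1}T_\Gamma$ zeros in $\{|z|\leq R/8\}$. By \eqref{eq:C0}, $|D_\Gamma(C_0)|\geq e^{-1}$. We conclude by Jensen's formula centred at $C_0$.
\end{proof}

For large $r$, let $\Gamma_r$ be given by Proposition \ref{prop:packing} with $\ell=r^{1-s}$, and let $\eta_r$ be given by Lemma \ref{lem:eta}. Set $\varepsilon_r=e^{-4C_3r}$, so that $\|\eta_r\|_\Sigma\leq\varepsilon_r^{-1/4}$. For $|t|<2\varepsilon_r$, the potential
\[
W_t=\I\log(1+t\eta_r)
\]
belongs to $\E$, and $\|W_t\|\leq C\varepsilon_r^{3/4}$.

\begin{prop}\label{prop:lower}
There are $\kappa,c>0$ such that, for large $r$ and every real $\tau\in\E$ with $\tau\geq1$,
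\[
\max_{|z|=\kappa r,\ |t|=\varepsilon_r}\log|D(-z\tau+W_t)|\geq c\,r^n\,\Pi^-(r^{1-s}).
\]
\end{prop}

\begin{proof}
Let $R=\kappa r$ and write $D(-z\tau+W_t)=\sum_Nf_N(z)t^N$. The $f_N$ are entire. Let $\mathsf M$ be the larger of $1$ and the maximum of $|D(-z\tau+W_t)|$ in the statement. Cauchy's inequality gives
\begin{equation}\label{eq:circle}
\log|f_N(z)|\leq\log\mathsf M+4C_3rN\qquad\text{for }|z|=R .
\end{equation}
For large $\Re z$ we also have
\[
D(-z\tau+W_t)=\exp\Big(-\sum_\gamma a_\gamma e^{-z\int_\gamma\tau}\prod_{x\in\gamma\cap\Sigma}(1+t\eta_r(x))\Big).
\]
The product is a polynomial in $t$, bounded by $(1+|t|)^{T_\gamma/t_0}$. By \eqref{eq:C0}, the right-hand side is holomorphic and bounded by $e$ in the whole region $\Re z>C_0+t_0^{-1}\log(1+|t|)$. At $t=1$ it equals $D_{\Gamma_r}(z)$, by Lemma \ref{lem:eta}. So, for $\Re z\geq C$,
\begin{equation}\label{eq:halfplane}
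\log|f_N(z)|\leq1-\tfrac12Nt_0\Re z,\qquad\sum_Nf_N(z)=D_{\Gamma_r}(z).
\end{equation}

Seen from any point of $\{|z|\leq R/2\}$, the arc $|\arg z|\leq\pi/3$ of the circle $|z|=R$ has harmonic measure at least $1/9$. We use \eqref{eq:halfplane} on this arc and \eqref{eq:circle} on the rest of the circle. Since $\log|f_N|$ is subharmonic,
\[
\log|f_N(z)|\leq\log\mathsf M+1+4C_3rN-\tfrac1{36}Nt_0\kappa r\qquad\text{for }|z|\leq R/2 .
\]
For large $\kappa$ this gives $|f_N|\leq e\,2^{-N}\mathsf M$. The identity in \eqref{eq:halfplane} then extends to the disc $|z|\leq R/2$, where we obtain $|D_{\Gamma_r}|\leq2e\mathsf M$. Lemma \ref{lem:local} and the bound $T_{\Gamma_r}\geq c\,\Pi^-(r^{1-s})$ end the proof.
\end{proof}

Taking $\tau=1$, we find for $s>1$ that
\begin{equation}\label{eq:rho_lower}
\rho\geq n+(s-1)\delta^- .
\end{equation}

\subsection{The analytic case}\label{sec:analytic}

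When $s=1$ the function $\eta$ cannot be taken in $\E$. Approximating $\eta$ itself would be too crude. We approximate instead the product $\prod(1+\eta(x))$, by truncating it according to its total frequency.

\begin{prop}\label{prop:analytic}
If $s=1$ and $H$ is large, then $\rho\geq n$. Thus \eqref{eq:rho_lower} holds for all $s\geq1$.
\end{prop}

\begin{proof}
Suppose that $\rho<\rho'<n$, with $\rho'>1$. Choose $1<s'<s''$ so close to $1$ that
\[
b:=\frac{\rho'}{(\rho'-1)s''}>\frac n{n-1}.
\]
Fix a primitive closed orbit $\gamma_0$, of length $T_*$. We apply \S\ref{sec:isolate} in the class $\G^{s'}$, with $\Gamma=\{\gamma_0\}$ and $\tau=1$. This gives a fixed function $\eta$, and potentials $W_t=\I\log(1+t\eta)$ that are holomorphic and bounded in some $\E^{s',H'}$ for $|t|\leq t_1<1$.

Expanding the exponential, we write $D(V)=\sum_\g A_\g e^{\int_\g V}$ for $\Re V\leq-C_0$. Here $\g$ runs over the finite formal sums of primitive closed orbits, of total length $T_\g$, and $\sum|A_\g|e^{-C_0T_\g}\leq e$. In particular $D_\Gamma(z)=\sum_jA_{j\gamma_0}e^{-zjT_*}$. We will prove that
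\begin{equation}\label{eq:goal}
|A_{j\gamma_0}|\leq\exp(-cj^b)\qquad\text{for large }j .
\end{equation}
This implies that $D_\Gamma$ has order at most $b/(b-1)<n$, which contradicts Lemma \ref{lem:local}.

\textbf{Truncation.} Embed $M$ analytically in a torus \cite{Morrey}. Extend $W_t$ to the torus by means of an analytic tubular neighbourhood and a $\G^{s'}$ cutoff. Let $W_t^{(k)}$ be the restriction to $M$ of the part of its Fourier series with $|\xi|_1=k$. Then
\[
\sum_ke^{k^{1/s''}}\sup|W_t^{(k)}|\leq C,\qquad\|W_t^{(k)}\|\leq C^{k+1}.
\]
The second bound holds as soon as $H$ is so large that the characters $e^{\pm ix_l}$ belong to the algebra $\E$. So $W_{t,w}=\sum_kw^kW_t^{(k)}$ is holomorphic and bounded in $\E$ for $|t|\leq t_1$ and small $|w|$. Write
\[
\exp\int_\g W_{t,w}=\sum_{N,k}\theta_{N,k}(\g)\,t^Nw^k .
\]
The weight $e^{k^{1/s''}}$ is submultiplicative. Hence $\sum_k|\theta_{N,k}(\g)|e^{k^{1/s''}}\leq t_1^{-N}e^{CT_\g}$. At $w=1$ the series is the polynomial $\prod_{x\in\g\cap\Sigma}(1+t\eta(x))$. It has degree at most $T_\g/t_0$, and its value at $t=1$ is the indicator $\mathbf 1(\g)$ of $\N\gamma_0$.

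Let $L=jT_*$ and $m=\lfloor L^{\rho'/(\rho'-1)}\rfloor$, with $j$ large. Set
\[
\Theta(\g)=\sum_{N\leq6L/t_0}\ \sum_{k\leq m}\theta_{N,k}(\g).
\]
We have just seen that
\begin{equation}\label{eq:Theta}
|\Theta(\g)-\mathbf 1(\g)|\leq\begin{cases}\exp(CL-m^{1/s''})&\text{if }T_\g\leq6L,\\ \exp(CT_\g)&\text{if }T_\g>6L.\end{cases}
\end{equation}
The series $\Psi(z)=\sum_\g A_\g\Theta(\g)e^{-zT_\g}$ converges for $\Re z\geq C$. It is the sum of the coefficients of $t^Nw^k$ in $D(-z+W_{t,w})$, for $N\leq6L/t_0$ and $k\leq m$. So $\Psi$ is entire and, by Cauchy's inequalities,
\begin{equation}\label{eq:Psi}
\log|\Psi(z)|\leq C_4m+\Lc(|z|+C_4).
\end{equation}

\textbf{Localization in length.} Let $\varphi(T)=\big((T/L)e^{1-T/L}\big)^m$. Then $0\leq\varphi\leq1=\varphi(L)$, and $\varphi(T)\leq e^{-mT/(2L)}$ for $T\geq6L$. For $0\leq y\leq2\pi/T_*$,
\[
\sum_\g A_\g\Theta(\g)\varphi(T_\g)e^{-iyT_\g}=\Big(-\frac eL\Big)^m\Psi^{(m)}\Big(\frac mL+iy\Big).
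\]
Apply Cauchy's inequality on a circle of radius $e^{C_4+2}m/L$, with \eqref{eq:Psi} and $m!\leq m^m$. The right-hand side is then at most $\exp(-m+\Lc(Cm/L))$. This is less than $e^{-m/2}$, because $(m/L)^{\rho'}\leq m+1$ and $\rho<\rho'$.

Since $m/L\to+\infty$, the bounds \eqref{eq:Theta} show that replacing $\Theta$ by $\mathbf 1$ changes the left-hand side by at most $\exp(CL-m^{1/s''})+e^{-m}$. After this replacement, multiply by $e^{iyL}$ and average over $y$. Only the term $A_{j\gamma_0}$ remains. As $m^{1/s''}\sim L^b$ with $b>1$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Typical time changes}\label{sec:typical}

We will use the following comparison. Let $P$ be a polynomial of degree at most $m$ on the complexification of a real normed space, and let $a,a'$ be in the real unit ball. Then
\begin{equation}\label{eq:realcomplex}
|P(a+ia')|\leq C^m\sup_{\text{real unit ball}}|P|,
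\end{equation}
with an absolute constant $C$. Indeed, $P(ua+u'a')$ is bounded by this supremum on $[-\frac12,\frac12]^2$, and Chebyshev's inequality applies in each of the two variables.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The number $\rho$ satisfies \eqref{eq:rho_upper} and \eqref{eq:rho_lower}. Write $D=\sum_kP_k$, with $P_k$ homogeneous of degree $k$, and let $\|P_k\|$ be the supremum of $|P_k|$ on the unit ball. By Cauchy's inequalities,
\[
\rho=\limsup_{k\to+\infty}\frac{k\log k}{\log(1/\|P_k\|)}.
\]
The order of $\zeta_{X/\tau}(z)=D(-z\tau)$ is given by the same formula, with $|P_k(\tau)|$ in place of $\|P_k\|$. It is thus at most $\rho$.

Choose $k_j\geq e^j$ along which the upper limit is attained. By \eqref{eq:realcomplex}, there are real $V_j$ in the unit ball with $|P_{k_j}(V_j)|\geq C^{-k_j}\|P_{k_j}\|$. The order is equal to $\rho$ on the $G_\delta$ set
\[
\mathcal A=\big\{\tau:\ |P_{k_j}(\tau)|>j^{-4k_j}|P_{k_j}(V_j)|\text{ for infinitely many }j\big\}.
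\]
Let $\omega=\sum_jj^{-2}\omega_jV_j$, with $\omega_j$ independent and uniform on $[-1,1]$. As a polynomial in $\omega_j$, the quantity $P_{k_j}(\tau_0+\omega)$ has leading coefficient $j^{-2k_j}P_{k_j}(V_j)$. By P\'olya's inequality, a monic polynomial of degree $k$ has modulus at most $\epsilon^k$ on a subset of $\R$ of length at most $4\epsilon$. So the $j$-th inequality fails with probability at most $2j^{-2}$. By the Borel--Cantelli lemma, $\tau_0+\omega\in\mathcal A$ almost surely. In particular $\mathcal A$ is dense, hence residual.

It remains to count the zeros when $\zeta_{X/\tau}$ has order $\rho$. Jensen's formula gives $\limsup\log N_{X/\tau}(r)/\log r\leq\rho$. If the inequality were strict, Hadamard's theorem would give $\zeta_{X/\tau}=e^Pf$, with $f$ of order less than $\rho$ and $P$ a polynomial of degree $\rho\geq n\geq3$. Then $\zeta_{X/\tau}$ would tend to $0$ along some ray of the open right half-plane. But it tends to $1$ there.
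\end{proof}

\subsection{Volume-preserving flows}\label{sec:volume}

The proof of Theorem \ref{thm:main}(ii) takes advantage of the smallness of $W_t$. At that scale $D$ is close to a polynomial of low degree, and such a polynomial is rarely small. We use the Remez inequality of Brudnyi and Ganzburg \cite{BG}: if $P$ has degree at most $m$ on $\R^m$, and $A\subset[-1,1]^m$ has relative measure $\epsilon$, then
\begin{equation}\label{eq:remez}
\sup_{[-1,1]^m}|P|\leq(4m/\epsilon)^m\sup_A|P|.
\end{equation}
It extends to complex coefficients by considering $\Re(e^{i\theta}P)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By Lemma \ref{lem:cover}, $r^n\Pi^\pm(r^{1-s})\asymp r^{1+ds}$. The upper bound is thus given by Theorem \ref{thm:upper}.

\textbf{Growth of the determinant.} For $r=2^j$ with $j\geq j_0$, let
\[
\omega^{(j)}=\sum_{k\geq1}\omega_{j,k}\,\varepsilon_r^k\,\I(\eta_r^k),\qquad\omega=\sum_{j\geq j_0}\omega^{(j)},
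\]
where the $\omega_{j,k}$ are independent and uniform on $[-1,1]$. The series converges normally, so the law of $\omega$ has compact support in $\E$.

Fix a real $\tau_0\in\E$, a rational $a\in(0,1)$ and a large $j$. Condition on $\tau_j=\tau_0+\omega-\omega^{(j)}$, and assume that $\tau_j\geq a$. Proposition \ref{prop:lower}, applied to $\tau_j/a$, gives $z$ and $t$ with $|z|=\kappa r/a$, $|t|=\varepsilon_r$ and $\log|D(-z\tau_j+W_t)|\geq c\Lambda$, where $\Lambda=r^{1+ds}$. For a sequence $u=(u_k)_{k\geq1}$, set
\[
f(u)=D\Big(-z\Big(\tau_j+\sum_{k\geq1}u_k\varepsilon_r^k\,\I(\eta_r^k)\Big)\Big).
\]
At $u_k^*=(-t/\varepsilon_r)^k/(kz)$, which is a point of the unit polydisc, we have $|f(u^*)|\geq e^{c\Lambda}$. By Proposition \ref{prop:upper}, $|f|\leq e^{C\Lambda}$ on the much larger polydisc $|u_k|\leq\varepsilon_r^{-k/2}$.

Expand $f\big((w^ku_k)_k\big)=\sum_lw^lf_l(u)$. Each $f_l$ is a polynomial of degree at most $l$ in $u_1,\dots,u_l$, and it is bounded by $e^{C\Lambda}\varepsilon_r^{l/2}$ on the unit polydisc. Hence there is $m=\O(\Lambda/r)$ such that $P=\sum_{l\leq m}f_l$ satisfies $|f-P|\leq1$ there.

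Suppose that $|P|\leq e^{c\Lambda/2}$ on a subset of $[-1,1]^m$ of relative measure $1/r$. Then \eqref{eq:remez} and \eqref{eq:realcomplex} give
\[
|P(u^*)|\leq(Cmr)^me^{c\Lambda/2}=e^{(c/2+o(1))\Lambda},
\]
which is false for large $j$. So, with conditional probability at least $1-2^{-j}$, we have $|D(-z(\tau_0+\omega))|\geq e^{c\Lambda/3}$.

If $\min(\tau_0+\omega)>a$, then $\tau_j\geq a$ for all large $j$. By the Borel--Cantelli lemma, and since $a$ is arbitrary, the following holds almost surely. If $\tau=\tau_0+\omega$ is positive, there is $c>0$ such that
\begin{equation}\label{eq:allr}
\max_{|z|\leq r}\log|\zeta_{X/\tau}(z)|\geq c\,r^{1+ds}\qquad\text{for all large }r .
\end{equation}

\textbf{Counting the zeros.} Fix such a $\tau$, and let $U_r(z)=r^{-1-ds}\log|\zeta_{X/\tau}(rz)|$. These subharmonic functions are locally uniformly bounded from above, and they tend to $0$ on $\{\Re z>0\}$ as $r\to+\infty$. Suppose that $r^{-1-ds}N_{X/\tau}(r)\to0$ along a sequence. By \cite[Theorem 4.1.9]{Hor}, a subsequence of the $U_r$ converges in $L^1_{\rm loc}$ to a subharmonic function $U$, and the upper limit of $\max_{|z|\leq1/2}U_r$ is at most $\max_{|z|\leq1/2}U$. The function $U$ is harmonic in the unit disc and vanishes on its right half. So it vanishes on the whole disc, which contradicts \eqref{eq:allr}.
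\end{proof}

\section{The exponents $\delta^\pm$}\label{sec:exponents}

This last section is purely dynamical. We prove the two following statements.

\begin{prop}\label{prop:dissipative}
If $X$ preserves no volume, then $\delta^+<d$.
\end{prop}

\begin{prop}\label{prop:dim3}
If $n=3$, then $\delta^-=\delta^+=\delta$.
\end{prop}

Theorem \ref{thm:main}(i) follows from Proposition \ref{prop:dissipative} and Theorem \ref{thm:upper}. Theorem \ref{thm:exact} follows from Proposition \ref{prop:dim3}, Theorem \ref{thm:lower}, \eqref{eq:timechange} and \eqref{eq:rho_upper}.

For a fixed large $T$, the functions
\[
\psi_u=T^{-1}\log|\det\mathrm d\phi_T|_{E_u}|,\qquad\psi_s=-T^{-1}\log|\det\mathrm d\phi_T|_{E_s}|
\]
are positive and H\"older continuous. Up to a bounded error, their integrals along an orbit segment are the logarithms of the unstable Jacobian and of the inverse stable Jacobian. We write $\int_a^b\psi$ for $\int_a^b\psi(\phi_tx)\,\mathrm dt$. Fix a small $\epsilon_0$, and let
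\[
B_{[a,b]}(x)=\{y:\dist(\phi_tx,\phi_ty)\leq\epsilon_0\text{ for }a\leq t\leq b\}.
\]
We use the following classical facts, for H\"older functions $\psi$ \cite{BR,FH}. The flow is not assumed to be transitive.
\begin{enumerate}[label=(\alph*)]
\item The pressure $P(\psi)$ is the maximum of $h_\mu+\int\psi\,\mathrm d\mu$ over the ergodic measures. For every $\epsilon>0$ and every $(t,\epsilon_0)$-separated set $S$, we have $\sum_{x\in S}\exp\int_0^t\psi\leq C_\epsilon e^{(P(\psi)+\epsilon)t}$.
\item On $B_{[0,t]}(x)$, the integral $\int_0^t\psi$ varies by $\O(1)$. The Riemannian volume of this set is $\O(\exp(-\int_0^t\psi_u))$.
\item On a basic set $\Omega$, the function $\psi$ has a unique equilibrium state $\mu_\psi$. For $x\in\Omega$, we have $\mu_\psi(B_{[a,b]}(x))\asymp\exp\big(\int_a^b\psi-(b-a)P_\Omega(\psi)\big)$.
\item Every ergodic measure satisfies $h_\mu\leq\int\psi_u\,\mathrm d\mu$. A basic set $\Omega$ is an attractor if and only if $P_\Omega(-\psi_u)=0$. The same holds for the reversed flow, with $\psi_s$.
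\end{enumerate}

\subsection{Dissipative flows}

\begin{proof}[Proof of Proposition \ref{prop:dissipative}]
We first check that $P_0:=P(-\frac12(\psi_u+\psi_s))$ is negative. If not, (a) and (d) give an ergodic measure with $h_\mu=\int\psi_u\,\mathrm d\mu=\int\psi_s\,\mathrm d\mu$. The basic set that carries it is both an attractor and a repeller. It is therefore open, and equal to $M$. Moreover $\mu$ is the equilibrium state of both $-\psi_u$ and $-\psi_s$, with zero pressure. By (c), $\int_\gamma\psi_u=\int_\gamma\psi_s$ for all closed orbits, that is, $\int_\gamma\operatorname{div}X=0$. By Liv\v sic's theorem $X$ then preserves a volume, contrary to our assumption.

Let $J_t$ be the Jacobian of $\phi_t$, so that $\log J_t=\int_0^t(\psi_u-\psi_s)+\O(1)$. For $t>0$, cover $M$ by the sets $B_{[0,t]}(x)$, with $x$ in a maximal $(t,\epsilon_0)$-separated set. A change of variables, followed by (a) and (b), gives
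\[
\int_MJ_{-t}^{1/2}\,\mathrm{dvol}=\int_MJ_t^{1/2}\,\mathrm{dvol}\leq Ce^{P_0t/2}.
\]
Take $t=\epsilon\log(1/\ell)$, with $\epsilon$ so small that $\log J_{\pm t}$ varies by at most $1$ on balls of radius $\ell$. Let $A_\pm=\{J_{\pm t}\geq1\}$. The $\ell$-neighbourhood of $A_\pm$ has volume $\O(e^{P_0t/2})$. So $A_+\cup A_-$ is covered by $C\ell^{-n}e^{P_0t/2}$ balls of radius $\ell/2$.

On the other hand, $J_{-t}\circ\phi_t=1/J_t$, so that $M=A_+\cup\phi_{-t}(A_-)$. Hence $\mu(A_+\cup A_-)\geq1/2$ for every invariant probability measure. Lemma \ref{lem:cover} gives $\delta^+\leq d-\epsilon|P_0|/2$.
\end{proof}

\subsection{Flows in dimension three}

Let $n=3$ and $L=\log(1/\ell)$. Define $a=a(x)$ and $b=b(x)$, both comparable to $L$, by
\[
\int_0^a\psi_u=L=\int_{-b}^0\psi_s .
\]
The stable and unstable manifolds are curves. So the local product structure and bounded distortion give
\begin{equation}\label{eq:tube}
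\phi_{[0,c]}\big(B(x,c\ell)\big)\subset B_{[-b,a]}(x)\subset\phi_{[-1,1]}\big(B(x,C\ell)\big).
\end{equation}
Below, $\epsilon>0$ is small, and the constants $C$ in exponents do not depend on it.

\begin{proof}[Proof of Proposition \ref{prop:dim3}]
\textbf{Proof that $\delta^-\geq\delta$.} Let $\mu$ be ergodic, carried by the basic set $\Omega$, with entropy $h$ and exponents $\lambda_u=\int\psi_u\,\mathrm d\mu$ and $\lambda_s=\int\psi_s\,\mathrm d\mu$. Let $\bar\psi_u$ and $\bar\psi_s$ be the averages of $\psi_u$ and $\psi_s$ along the flow over a long fixed time, and set
\[
\psi=-h\max\big(\bar\psi_u/\lambda_u,\ \bar\psi_s/\lambda_s\big).
\]
This function is H\"older continuous. By the ergodic theorem, we may arrange that $\int\psi\,\mathrm d\mu\geq-h-\epsilon$, so that $P_\Omega(\psi)\geq-\epsilon$. At every point we have $\int_0^a\psi\leq-hL/\lambda_u+\O(1)$ and $\int_{-b}^0\psi\leq-hL/\lambda_s+\O(1)$. By (c), for $x\in\Omega$,
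\[
\mu_\psi(B_{[-b,a]}(x))\leq C_\epsilon\,\ell^{\,h/\lambda_u+h/\lambda_s-C\epsilon}.
\]
By \eqref{eq:tube}, this set contains at least $c/\ell$ disjoint translates of $B(x,c\ell)$ under the flow. Hence $\sup_x\mu_\psi(B(x,\ell))\leq C_\epsilon\ell^{1+h/\lambda_u+h/\lambda_s-C\epsilon}$. This proves that $\delta^-\geq\delta$.

\textbf{Proof that $\delta^+\leq\delta$.} For $\theta\in[0,1]$, let $\psi_\theta=\theta^2\psi_u+(1-\theta)^2\psi_s$. Every ergodic measure satisfies
\[
h_\mu\leq\delta\,\frac{\lambda_u\lambda_s}{\lambda_u+\lambda_s}\leq\delta\big(\theta^2\lambda_u+(1-\theta)^2\lambda_s\big).
\]
So $P(-\delta\psi_\theta)\leq0$. We claim that every orbit segment of length $CL/\epsilon$ contains a point at which
\begin{equation}\label{eq:good}
\int_{-b}^a\psi_\theta\leq(1+C\epsilon)L\qquad\text{for some }\theta .
\end{equation}

To see this, parametrize the orbit of the midpoint of the segment by $u=\int_0^t\psi_u$, and let $S(u)=\int_0^t\psi_s$. The function $S$ is $\mathcal C^1$, with $C^{-1}\leq S'\leq C$. Let $u_0$ be a maximum point of $S(u)-\epsilon u^2/L$, and let $\varsigma=S'(u_0)=2\epsilon u_0/L$. Then $|u_0|\leq CL/\epsilon$, and
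\[
S(u_0+v)-S(u_0)\leq\varsigma v+\epsilon v^2/L\qquad\text{for all }v\in\R .
\]
At the point of parameter $u_0$, the choices $v=L$ and $v=-\int_{-b}^0\psi_u$ give respectively
\[
\int_0^a\psi_s\leq(\varsigma+\epsilon)L,\qquad\int_{-b}^0\psi_u\leq(1+C\epsilon)L/\varsigma .
\]
For $\theta=\varsigma/(1+\varsigma)$ we have $\theta^2(1+1/\varsigma)+(1-\theta)^2(1+\varsigma)=1$, which proves the claim.

Increasing $C$, we may restrict $\theta$ in \eqref{eq:good} to a finite set depending only on $\epsilon$. Let $A$ be the set of points at which \eqref{eq:good} then holds. Split $A$ into $\O_\epsilon(L^2)$ pieces according to $\theta$, $a'=\lceil a\rceil$ and $b'=\lceil b\rceil$. In each piece, take a maximal subset whose image under $\phi_{-b'}$ is $(a'+b',\epsilon_0)$-separated. By (a), applied to $-\delta\psi_\theta$, and by \eqref{eq:good}, it has at most $C_\epsilon\ell^{-\delta-C\epsilon}$ elements. The sets $B_{[-b,a]}(x)$ centred at its elements cover the piece.

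By \eqref{eq:tube}, the set $\phi_{[0,1]}(A)$ is thus covered by $C_\epsilon L^2\ell^{-1-\delta-C\epsilon}$ balls of radius $\ell/2$. By the claim, every orbit spends a proportion at least $c\epsilon/L$ of its time in this set. So it has measure at least $c\epsilon/L$ for every invariant probability measure. Lemma \ref{lem:cover} gives $\delta^+\leq\delta+C\epsilon$. Since $\epsilon$ is arbitrary and $\delta^-\leq\delta^+$, the proof is complete.
\end{proof}

\end{document}
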